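# Martingales in UMD spaces are pathwise Hilbertian: a solution of the RMF problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Rademacher maximal function is bounded in every UMD space, answering a question of Hytönen, McIntosh and Portal from 2008. Their solution of the vector-valued Kato square root problem therefore holds in all UMD spaces. We also prove a stronger structural theorem. Almost every path of a martingale in a UMD space of cotype $q$ lies in a Hilbert subspace, where it has finite $r$-variation for any prescribed $r>q$. The corresponding norm satisfies Burkholder–Davis–Gundy estimates for all $1\le p<\infty$. In the opposite direction, superreflexivity does not imply the RMF property, and the operator-valued analogue fails for UMD spaces.

## 1. Introduction

### The problem and previous results

Doob's inequality places the path of a martingale in a ball of controlled radius. In infinite dimensions one often needs more. Veraar and Yaroslavtsev [VY], building on work of Bourgain and Rubio de Francia, showed that in a UMD Banach *function* space the path lies in an order interval of controlled size. They also proved a Burkholder–Davis–Gundy (BDG) inequality for $1<p<\infty$. Yaroslavtsev [Y] extended the square-function half of their theorem to all UMD spaces and to $p=1$. The maximal half depends on the lattice structure.

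Its standard lattice-free substitute is due to Hytönen, McIntosh and Portal [HMP]. For a subset $A$ of a Banach space $X$, and independent random signs $\varepsilon_i$, put
$$
\mathcal R(A)=\sup\Big\{\Big(\mathbb E\Big\|\sum_i\varepsilon_i\lambda_i y_i\Big\|^2\Big)^{1/2}:\ y_i\in A,\ \sum_i|\lambda_i|^2\le1\Big\},
$$
where the sums are finite. The *Rademacher maximal function* of $f:\mathbb R^d\to X$ is
$$M_Rf(x)=\mathcal R\{\langle f\rangle_Q:\ Q\ni x\text{ a dyadic cube}\},$$
where $\langle f\rangle_Q$ is the average over $Q$. The space $X$ has the *RMF property* if $M_R$ is bounded from $L^p(\mathbb R^d;X)$ to $L^p(\mathbb R^d)$. This does not depend on $p\in(1,\infty)$ [HMP, Proposition 7.1].

RMF is known for spaces of type 2, UMD function lattices and reflexive noncommutative $L^p$-spaces [HMP]. It implies nontrivial type [K1], and it is equivalent to a vector-valued Carleson embedding theorem [HK]. Whether UMD implies RMF was asked in [HMP, Section 2] and again in [K2]. Lorist [Lo] lists this as open, together with the question whether nontrivial type suffices. To my knowledge both questions have remained open. We answer both.

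### New results

**Theorem A.** *Every UMD space has the RMF property.*

The dual of a UMD space is UMD. Hence the hypothesis "$X$ and $X^*$ have RMF" can be removed from the main results of [HMP, Section 3]. In particular:

**Corollary (Kato's problem in UMD spaces).** *Let $X$ be a complex UMD space and let $A,A^{-1}\in L^\infty(\mathbb R^d;\mathcal L(\mathbb C^d))$. Suppose $L=-\operatorname{div}A\nabla$ is sectorial on $L^p(\mathbb R^d;X)$ for all $p$ in an open interval $I\subset(1,\infty)$. The following are equivalent.*

1. *For all $p\in I$ and $a,b\in\{0,1\}$, the family $\{(t\sqrt{-\Delta})^a(1+t^2L)^{-1}(t\sqrt{-\Delta})^b\}_{t>0}$ is $R$-bounded on $L^p(\mathbb R^d;X)$.*
2. *For all $p\in I$, the operator $L$ has an $H^\infty$-calculus on $L^p(\mathbb R^d;X)$, and $\|\sqrt Lu\|_p\eqsim\|\nabla u\|_p$.*

Our main theorem says much more than RMF. A *Hilbert subspace* of $X$ is a Hilbert space $H\subset X$ whose norm satisfies $\|y\|\le|y|_H$. It need not be closed in $X$. For a path $x=(x_t)$ in $X$ and $2\le r<\infty$, define
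$$
\|x\|_{V^r(H)}=\sup_{N\ge0}\ \sup_{t_0<\dots<t_N}\Big(|x_{t_0}|_H^r+\sum_{i=1}^N|x_{t_i}-x_{t_{i-1}}|_H^r\Big)^{1/r},
\qquad
\mathfrak h_r(x)=\inf_H\|x\|_{V^r(H)}.
$$
The infimum is over all Hilbert subspaces containing the path, and is $\infty$ if there are none. Orthogonality of random signs in $H$ gives
$$
\sup_t\|x_t\|\le\mathcal R\{x_t\}_t\le\mathfrak h_r(x).\tag{1.1}
$$
Write $M^*=\sup_t\|M_t\|$. Recall that every UMD space has finite cotype.

**Theorem B.** *Let $X$ be a UMD space of cotype $q$, let $q<r<\infty$, and let $M$ be an $X$-valued càdlàg local martingale. For $1\le p<\infty$,*
$$
\|M^*\|_p\le\big\|\mathcal R\{M_t:t\ge0\}\big\|_p\le\|\mathfrak h_r(M)\|_p\le C_{p,r,X}\|M^*\|_p.\tag{1.2}
$$
*Without any integrability assumption, almost every path lies in a Hilbert subspace $H_\omega$, in which it is càdlàg and has finite $r$-variation on bounded intervals. If the path is continuous in $X$, it is continuous in $H_\omega$.*

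Thus an ellipsoid takes the place of the order interval in [VY]. The space $H_\omega$ depends on the whole path.

The case of a Hilbert space $X$ is Lépingle's inequality [Le]. Pisier and Xu [PX] bounded the $r$-variation in the norm of $X$. The Hilbertian bound appears to be new even for $X=L^q$ with large $q$. By [Y], when $M_0=0$ all quantities in (1.2) are also equivalent to the $L^p$-norm of the Gaussian square function of $M$.

The range of $r$ is optimal up to the endpoint. Indeed, (1.2) applied to Rademacher sums forces $X$ to have cotype $r$.

Both theorems rest on an estimate for increments over intervals that may depend on the whole path. With independent standard Gaussians $\gamma_i$, write
$$[y_i]_i=\Big(\mathbb E\Big\|\sum_i\gamma_iy_i\Big\|^2\Big)^{1/2}.$$
We call the vectors $x_{b_i}-x_{a_i}$ *non-overlapping increments* if $a_1\le b_1\le a_2\le\dots\le b_N$. Taking the supremum over all such choices, set
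$$G_N(x)=\sup\,[x_{b_i}-x_{a_i}]_{i=1}^N.$$
Let $\operatorname{var}_s(x)=\sup(\sum_i\|x_{t_i}-x_{t_{i-1}}\|^s)^{1/s}$ be the usual $s$-variation.

**Theorem C.** *Let $X$ be UMD, $M$ an $X$-valued càdlàg local martingale, and $1\le p<\infty$. Then*
$$\|G_N(M)\|_p\le C_{p,X}\log(N+1)\,\|M^*\|_p .$$
*Consequently, for every $s>2$, regardless of the cotype of $X$,*
$$\Big\|\sup_{\|x^*\|\le1}\operatorname{var}_s\langle M,x^*\rangle\Big\|_p\le C_{p,s,X}\|M^*\|_p.$$

Some growth in $N$ is necessary, since Brownian motion has infinite 2-variation. We do not claim that the logarithm is optimal.

The next result shows that neither nontrivial type nor superreflexivity implies RMF.

**Theorem D.** *Let $1<t\le2\le q<\infty$.*

1. *If $1/t-1/q>1/2$, there is a superreflexive Banach lattice of type $t$ and martingale cotype $q$ without RMF.*
2. *If $1/t-1/q<1/2$, every space of type $t$ and martingale cotype $q$ has RMF.*

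Part 2 is essentially a combination of [PX] and [HV]. We include it to show that the threshold is sharp. The case of equality is not decided here.

Finally, RMF has an operator-valued version, defined for an embedding $X\subset\mathcal L(Y,Z)$ by using $R$-bounds of operators [K1, HK]. There are also multilinear versions. Di Plinio, Li, Martikainen and Vuorinen [DLMV] proved that bilinear singular integrals require only UMD, while their theorem for three or more inputs assumes a multilinear RMF condition. In these settings UMD is not enough.

**Theorem E.**

1. *There are UMD spaces $Y,Z$ and an isometric embedding $\ell^2\to\mathcal L(Y,Z)$ for which the operator-valued Rademacher maximal function is unbounded on every $L^p$.*
2. *There is a bounded trilinear map $\Pi:(\ell^4)^3\to\ell^{4/3}$ such that the trilinear Riesz transform*
$$
T(f,g,h)(x)=\int_{\mathbb R^3}\frac{\xi_3}{|\xi|}\,\Pi\big(\hat f(\xi_1),\hat g(\xi_2),\hat h(\xi_3)\big)e^{2\pi ix(\xi_1+\xi_2+\xi_3)}\,d\xi
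$$
*is unbounded from $\prod_{i=1}^3L^{p_i}(\mathbb R;\ell^4)$ to $L^p(\mathbb R;\ell^{4/3})$ for all $p,p_1,p_2,p_3\in(0,\infty)$.*

### Method and credit

The key observation is that, for the purpose of estimating $N$ arbitrary increments, finite cotype lets us replace a martingale by one whose length is polynomial in $N$. A dyadic decomposition then costs only $\log N$, whereas RMF tolerates a loss of $N^{1/2-\delta}$.

The stopping times are those of the classical proofs of Lépingle's inequality [PX], and the dyadic decomposition is that of Rademacher and Menshov. Section 4 is related to the $R$-boundedness of ranges of Besov functions [HV]. Lemma 5.2 is a form of a classical estimate for 2-summing norms [TJ], and the separation argument follows the pattern of Pietsch's domination theorem. The endpoint $p=1$ uses Davis's decomposition [D]. The counterexamples use tree lattices in the style of Bourgain [B] and the unboundedness of triangular truncation [KP].

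## 2. Preliminaries

The scalar field $\mathbb K$ is real or complex, and the $\gamma_i$ are $\mathbb K$-valued. Continuous-time filtrations satisfy the usual conditions. Constants $C$ never depend on the path, the martingale or its length.

We use the following standard facts [HNVW, Chapters 6–7].

- The expression $[y_i]_i$ is a norm on $X^N$, bounded by $\sum_i\|y_i\|$. It does not increase when entries are deleted or multiplied by scalars of modulus at most one.
- For a linear map $u:\mathbb K^N\to X$, the value $[uv_i]_i$ is the same for all orthonormal bases $(v_i)$.
- Gaussian sums dominate Rademacher sums up to an absolute constant. The two are equivalent in spaces of finite cotype.
- If $X$ has cotype $q$, there is $c\ge1$ such that
$$\Big(\sum_i\|y_i\|^q\Big)^{1/q}\le c\,[y_i]_i.\tag{2.1}$$

Let $X$ be UMD and $1<p<\infty$. Average the UMD inequality over signs, and apply the Kahane–Khintchine inequality and the Gaussian comparison. This gives
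$$
\big\|[f_k-f_{k-1}]_{k=1}^n\big\|_p\le B_p\|f_n\|_p\tag{2.2}
$$
for every $L^p$-martingale with $f_0=0$.

Only (2.1) and (2.2) are used in Theorems A–C. These theorems therefore hold for Garling's class $\mathrm{UMD}^+$ [G], which is strictly larger than UMD [vN].

We also use an elementary fact about the dyadic integer intervals $(i2^m,(i+1)2^m]$.

**Dyadic decomposition.** Every integer interval $(a,b]$ is a disjoint union of dyadic intervals, with at most two of each length.

To see this, take its maximal dyadic subintervals. Among three of equal length, the middle one could not be maximal.

## 3. Increments over arbitrary intervals

**Proposition 3.1.** *Let $X$ be UMD and $1<p<\infty$. Every $L^p$-martingale $f=(f_k)_{k=0}^n$ satisfies*
$$\|G_N(f)\|_p\le C_{p,X}\log(N+1)\|f_n\|_p.$$

*Proof.* We first prove a weak-type estimate when $f_0=0$. Fix $\lambda>0$. Define $\sigma_0=0$ and
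$$
\sigma_{j+1}=\inf\{k:\ \sigma_j<k\le n,\ \|f_k-f_{\sigma_j}\|>\lambda/N\},
$$
with $\inf\emptyset=\infty$. Let $L=\max\{j:\sigma_j<\infty\}$. By optional sampling, $g_j=f_{\sigma_j\wedge n}$ is a martingale, and $g_j=f_n$ for $j\ge n$. Put
$$S_m=[g_{(i+1)2^m}-g_{i2^m}]_{i\ge0}.$$
By (2.2),
$$\|S_m\|_p\le B_p\|f_n\|_p\qquad(m\ge0).\tag{3.1}$$

The first $L$ increments of $g$ have norm greater than $\lambda/N$. So (2.1) gives $L^{1/q}\lambda/N\le cS_0$. On the event $\{S_0\le\lambda\}$ we therefore have
$$L\le(cN)^q<2^\ell,\qquad\text{where }\ell=1+\lfloor q\log_2(cN)\rfloor.$$

Fix a sample point in this event and arbitrary times $a_1\le b_1\le\dots\le b_N$. Let $j(k)=\max\{j:\sigma_j\le k\}$. This function is nondecreasing, is at most $L$, and satisfies $\|f_k-g_{j(k)}\|\le\lambda/N$. Hence
$$
[f_{b_i}-f_{a_i}]_i\le2\lambda+[g_{j(b_i)}-g_{j(a_i)}]_i.
$$
The intervals $(j(a_i),j(b_i)]$ are disjoint and shorter than $2^\ell$. Decomposing them dyadically, we can write
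$$g_{j(b_i)}-g_{j(a_i)}=\sum_{m<\ell}(Z_{m,1,i}+Z_{m,2,i}).$$
For fixed $m$ and $e\in\{1,2\}$, the nonzero vectors $Z_{m,e,i}$ are increments of $g$ over distinct dyadic intervals of length $2^m$. Thus $[Z_{m,e,i}]_i\le S_m$. Taking the supremum over the times gives
$$
G_N(f)\le2\lambda+2\sum_{m<\ell}S_m\qquad\text{on }\{S_0\le\lambda\}.
$$
By Chebyshev's inequality and (3.1),
$$
\mathbb P\big(G_N(f)>4\ell\lambda\big)\le\mathbb P(S_0>\lambda)+\mathbb P\Big(\frac1\ell\sum_{m<\ell}S_m>\lambda\Big)\le\frac{2B_p^p\|f_n\|_p^p}{\lambda^p}.
$$

Subtracting $f_0$ does not change $G_N(f)$ and at most doubles $\|f_n\|_p$. So the sublinear operator
$$\xi\mapsto G_N\big((\mathbb E(\xi\mid\mathcal F_k))_{k\le n}\big)$$
has weak type $(p,p)$ with constant $C_{p,X}\ell$, for every $1<p<\infty$. Marcinkiewicz interpolation completes the proof. ∎

## 4. Chaining, and the proof of Theorem A

**Lemma 4.1.** *Let $x=(x_0,\dots,x_n)$ be a path in a Banach space, and let $\mu$ be a probability measure of full support on $\{0,\dots,n\}$. There are nondecreasing maps $\rho_j$, $j\ge0$, of this set into itself with the following properties.*

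1. *We have $\rho_0=0$. The map $\rho_j$ takes at most $2^j$ values, and is the identity for large $j$.*
2. *The function $D_j(a)=x_{\rho_{j+1}(a)}-x_{\rho_j(a)}$ has the form*
$$D_j=\sum_i\mathbf 1_{C_{j,i}}\,y_{j,i}$$
*with at most $2^j$ terms. For fixed $j$, the sets $C_{j,i}$ are disjoint, $\mu(C_{j,i})\le2^{-j}$, and the $y_{j,i}$ are non-overlapping increments of $x$.*

*Proof.* Let $F(a)=\mu\{0,\dots,a\}\in(0,1]$. Call the level sets of $\lceil2^jF\rceil$ the classes of level $j$. They are intervals, and there are at most $2^j$ of them. Let $\rho_j(a)$ be the least element of the class containing $a$. Each class $C$ of level $j$ satisfies
$$\mu(C\setminus\{\min C\})=F(\max C)-F(\min C)<2^{-j}.$$
In particular, the classes are singletons for large $j$. This proves 1.

A class $C$ of level $j$ is a union of at most two classes of level $j+1$. If it does not split, then $D_j=0$ on $C$. Otherwise let $C'$ be its left part and $C''$ its right part. Then $D_j=0$ on $C'$, and $D_j=x_{\min C''}-x_{\min C}$ on $C''\subset C\setminus\{\min C\}$. Both endpoints of this increment lie in $C$, so increments from different classes do not overlap. ∎

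**Lemma 4.2.** *In every Banach space, with an absolute constant $C$,*
$$\mathcal R\{x_0,\dots,x_n\}\le C\Big(\|x_0\|+\sum_{j\ge0}2^{-j/2}G_{2^j}(x)\Big).$$

*Proof.* Pass to Gaussian sums, in which repeated vectors can be merged. It suffices to bound $[\lambda_ax_a]_{a=0}^n$ when $\sum_a|\lambda_a|^2=1$. By continuity we may assume that all $\lambda_a\ne0$.

Apply Lemma 4.1 with $\mu(a)=|\lambda_a|^2$, so that $x_a=x_0+\sum_jD_j(a)$. For fixed $j$, the variables $\sum_{a\in C_{j,i}}\lambda_a\gamma_a$ are independent Gaussians of variance $\mu(C_{j,i})$. Therefore
$$
[\lambda_aD_j(a)]_a=[\mu(C_{j,i})^{1/2}y_{j,i}]_i\le2^{-j/2}G_{2^j}(x).
$$
Sum over $j$. ∎

*Proof of Theorem A.* Proposition 3.1 and Lemma 4.2 give
$$
\big\|\mathcal R\{f_0,\dots,f_n\}\big\|_p\le C\Big(1+\sum_{j\ge0}(j+1)2^{-j/2}\Big)\|f_n\|_p\le C'\|f_n\|_p
$$
for every finite martingale. Given $f\in L^p(\mathbb R^d;X)$, apply this on each dyadic cube of side $2^m$ to the averages at scales $2^m,\dots,2^{-m}$. Sum the $p$-th powers over the cubes and let $m\to\infty$ by monotone convergence. ∎

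## 5. Construction of the Hilbert subspace

This section is deterministic. Extend the norm of a Hilbert subspace by $+\infty$ to all of $X$, and call the resulting function a *majorant*.

Every linear contraction $T$ from a Hilbert space into $X$ defines a majorant,
$$|y|_T=\inf\{\|h\|:Th=y\}.$$
If $|\cdot|_1$ and $|\cdot|_2$ are majorants and $0<s<1$, then $(s|\cdot|_1^2+(1-s)|\cdot|_2^2)^{1/2}$ is a majorant. Its Hilbert subspace is the intersection of the two given ones.

**Lemma 5.1 (gluing).** *Let $|\cdot|_j$ be at most countably many majorants, and let $w_j>0$ satisfy $\sum_jw_j\le1$. There is a majorant such that*
$$\Big|\sum_jy_j\Big|^2\le\sum_j\frac{|y_j|_j^2}{w_j}$$
*for all finite sums.*

*Proof.* By Cauchy–Schwarz, $T(h_j)_j=\sum_jw_j^{1/2}h_j$ is a contraction from the Hilbert sum $\bigoplus_jH_j$ into $X$. Take $|\cdot|_T$. ∎

We often use the following consequence. Let $A_j>0$ be finitely many numbers, and glue with $w_j=A_j/\sum_iA_i$. For $2\le s<\infty$ and $X$-valued functions $Y_j$ on a finite set with a measure, the triangle inequality in $L^{s/2}$ gives
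$$
\big\||Y_j|_j\big\|_{L^s}\le A_j\ \text{ for all }j
\quad\Longrightarrow\quad
\Big\|\,\Big|\sum_jY_j\Big|\,\Big\|_{L^s}\le\sum_jA_j.\tag{5.1}
$$
The glued majorant does not depend on the $Y_j$. Taking $s=r$ therefore shows that $\mathfrak h_r$ satisfies the triangle inequality.

**Lemma 5.2.** *Let $X$ have cotype $q\in(2,\infty)$. For any $y_1,\dots,y_N\in X$ there is a majorant with*
$$\Big(\sum_i|y_i|^2\Big)^{1/2}\le CN^{1/2-1/q}[y_i]_i.$$

*Proof.* Put $\Gamma=c[y_i]_i$, with $c$ from (2.1), and assume $\Gamma>0$. Define $u:\mathbb K^N\to X$ by $ue_i=y_i$. Choose an orthonormal basis successively, with $v_k$ maximizing $\|uv\|$ among unit vectors orthogonal to $v_1,\dots,v_{k-1}$. The numbers $\|uv_k\|$ are nonincreasing and $[uv_k]_k=[y_i]_i$. So (2.1) gives $\|uv_k\|\le k^{-1/q}\Gamma$.

For $2^l\le N$, let $P_l$ be the orthogonal projection onto the span of the $v_k$ with $2^l\le k<2^{l+1}$. By the choice of $v_{2^l}$, we have $\|uP_l\|\le2^{-l/q}\Gamma$. The contraction $2^{l/q}\Gamma^{-1}uP_l$ defines a majorant $|\cdot|_l$ with
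$$
\sum_i|uP_le_i|_l^2\le2^{-2l/q}\Gamma^2\sum_i\|P_le_i\|_2^2\le2^{l(1-2/q)}\Gamma^2.
$$
Since $y_i=\sum_luP_le_i$, the claim follows from (5.1) by summing a geometric series. ∎

**Proposition 5.3.** *Let $X$ have cotype $q\in(2,\infty)$. Let $0<\eta<1/q$, put $\theta=1/q-\eta$, and let $1/\theta<r<\infty$. Suppose that $x=(x_0,\dots,x_n)$ satisfies $x_0=0$ and*
$$G_{2^j}(x)\le2^{j\eta}W\qquad(j\ge0).$$
*Then $\mathfrak h_r(x)\le CW$, with $C$ independent of $n$.*

*Proof.* We may assume $W>0$ and $n\ge1$. By Lemma 5.2, each family of at most $2^j$ non-overlapping increments $y_i$ of $x$ admits a majorant with
$$\Big(\sum_i|y_i|^2\Big)^{1/2}\le C2^{j(1/2-\theta)}W.\tag{5.2}$$
This majorant depends on the family. We must remove that dependence.

Fix $k\ge0$ and $K=2^k$. Let $\mathcal P$ be the finite set of tuples $P=(a_1\le b_1\le\dots\le b_K)$ with entries in $\{0,\dots,n\}$.

**Step 1: an averaged estimate.** We claim that for every probability measure $\pi$ of full support on $\mathcal P$ there is a majorant with
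$$
\Big(\mathbb E_\pi\sum_{i=1}^K|x_{b_i}-x_{a_i}|^2\Big)^{1/2}\le A_k:=C(k+1)2^{k(1/2-\theta)}W.\tag{5.3}
$$

Choose $P$ with law $\pi$, and then choose one of its $2K$ entries uniformly. The law $\mu$ of this entry has full support. Lemma 4.1 gives the finite decomposition
$$
x_{b_i}-x_{a_i}=\big(x_{\rho_k(b_i)}-x_{\rho_k(a_i)}\big)+\sum_{j\ge k}\big(D_j(b_i)-D_j(a_i)\big).\tag{5.4}
$$

For $j\ge k$, apply (5.2) to the family $(y_{j,i})_i$. The resulting majorant $|\cdot|_j$ satisfies
$$
\mathbb E_\pi\sum_i|D_j(b_i)-D_j(a_i)|_j^2
\le4K\int|D_j|_j^2\,d\mu
\le4K2^{-j}\sum_i|y_{j,i}|_j^2
\le CK2^{-2j\theta}W^2.
$$
The square roots of these bounds sum, over $j\ge k$, to at most $CK^{1/2-\theta}W$.

It remains to treat the first term in (5.4). Let $t_0<\dots<t_m$ be the values of $\rho_k$, so that $m<K$, and put $z_s=x_{t_s}$. For each $P$, the vectors $x_{\rho_k(b_i)}-x_{\rho_k(a_i)}$ are non-overlapping increments of $z$. Dyadic decomposition writes them as
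$$\sum_{l<k}\big(Z_{l,1}(P,i)+Z_{l,2}(P,i)\big).$$
For fixed $P,l,e$, the nonzero $Z_{l,e}(P,i)$ are increments of $z$ over distinct dyadic subintervals of $(0,m]$ of length $2^l$.

Apply (5.2) to the increments over *all* dyadic subintervals of $(0,m]$ of that length. There are at most $K$ of them, and they do not depend on $P$. We obtain a majorant $|\cdot|_l'$ with
$$\Big(\sum_i\big(|Z_{l,e}(P,i)|_l'\big)^2\Big)^{1/2}\le CK^{1/2-\theta}W\qquad\text{for every }P\text{ and }e.$$
Now use (5.1) on $\mathcal P\times\{1,\dots,K\}$, with the product of $\pi$ and counting measure. Gluing these $2k$ terms and the terms with $j\ge k$ proves (5.3).

**Step 2: a uniform estimate.** Consider the majorants that are finite on $x_0,\dots,x_n$. Each gives a vector $v\in\mathbb R^{\mathcal P}$, namely
$$v(P)=\sum_i|x_{b_i}-x_{a_i}|^2.$$
The set $\mathcal V$ of these vectors is convex. The majorants from Step 1 are of this kind, because $\pi$ has full support and $x_0=0$.

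Suppose $\mathcal V$ misses the open convex set $\{v:\max_Pv(P)<4A_k^2\}$. A separating functional is bounded above on the latter set, so its coefficients are nonnegative. After normalization it is a probability measure $\pi_0$ with $\mathbb E_{\pi_0}v\ge4A_k^2$ for all $v\in\mathcal V$.

Apply Step 1 to the average of $\pi_0$ and the uniform measure. It produces $v\in\mathcal V$ with $\mathbb E_{\pi_0}v\le2A_k^2$, a contradiction. Hence there is a majorant $|\cdot|_{(k)}$ with
$$
\Big(\sum_{i=1}^{2^k}|x_{b_i}-x_{a_i}|_{(k)}^2\Big)^{1/2}\le2A_k\qquad\text{for every }P\in\mathcal P.\tag{5.5}
$$

**Step 3: all scales at once.** Lemma 5.1 with $w_k=(k+2)^{-2}$ gives a majorant satisfying $|\cdot|\le(k+2)|\cdot|_{(k)}$ for every $k$.

Take any times $t_0<\dots<t_N$. Since $x_0=0$, the vector $x_{t_0}$ and the vectors $x_{t_i}-x_{t_{i-1}}$ are non-overlapping increments. List their $|\cdot|$-norms as $\alpha_1\ge\alpha_2\ge\cdots$, padded with zeros. Applying (5.5) to the $2^k$ largest gives
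$$\alpha_{2^k}\le C(k+2)^22^{-k\theta}W.$$
Since $r\theta>1$,
$$
\sum_i\alpha_i^r\le\sum_{k\ge0}2^k\alpha_{2^k}^r\le CW^r\sum_{k\ge0}(k+2)^{2r}2^{k(1-r\theta)}\le C'W^r.\qquad∎
$$

## 6. Proofs of Theorems B and C

On $X^{n+1}$, both $\Phi=G_N$ and $\Phi=\mathfrak h_r$ are seminorms satisfying
$$\Phi(x)\le\|x_0\|+\sum_k\|x_k-x_{k-1}\|.\tag{6.1}$$
For $\mathfrak h_r$, write $x$ as a sum of paths $y\mathbf 1_{\{k\ge j\}}$ and use a one-dimensional Hilbert subspace for each. In particular, both seminorms are continuous, so $\Phi(f)$ is measurable.

### Finite martingales, $p>1$

Increase $q$ slightly so that $2<q<r$, and choose $\eta>0$ with $1/q-\eta>1/r$. Put
$$W=\sum_{j\ge0}2^{-j\eta}G_{2^j}(f).$$
Proposition 3.1 gives $\|W\|_p\le C\|f_n\|_p$. Proposition 5.3, applied to each path of $f-f_0$, gives $\mathfrak h_r(f)\le\|f_0\|+CW$. Hence
$$\|\mathfrak h_r(f)\|_p\le C\|f_n\|_p\qquad(1<p<\infty).\tag{6.2}$$

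### Finite martingales, $p=1$

**Lemma 6.1.** *Let $\Phi$ be a seminorm on $X^{n+1}$ satisfying (6.1). Suppose that $A\ge1$ and $\|\Phi(f)\|_2\le A\|f_n\|_2$ for all martingales. Then $\mathbb E\Phi(f)\le CA\,\mathbb Ef^*$, with an absolute constant $C$.*

*Proof.* We may assume $f_0=0$ and $n\ge1$. Write $d_k=f_k-f_{k-1}$ and $d_k^*=\max_{j\le k}\|d_j\|$, with $d_0^*=0$. Use Davis's decomposition:
$$
u_k=d_k\mathbf 1_{\{\|d_k\|>2d_{k-1}^*\}},\qquad
h_k=\sum_{j\le k}\big(u_j-\mathbb E(u_j\mid\mathcal F_{j-1})\big),\qquad g=f-h.
$$
Since $\|u_k\|\le2(d_k^*-d_{k-1}^*)$, we have $\mathbb E\sum_k\|h_k-h_{k-1}\|\le8\mathbb Ef^*$. Thus $\mathbb E\Phi(h)\le8\mathbb Ef^*$ and $\mathbb Eg^*\le9\mathbb Ef^*$.

Also $\|g_k-g_{k-1}\|\le4d_{k-1}^*$. The adapted nondecreasing process
$$R_k=\max_{j\le k}\|g_j\|+4d_k^*$$
therefore satisfies $R_0=0$, $\|g_k\|\le R_{k-1}$ and $\mathbb ER_n\le17\mathbb Ef^*$.

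For $\lambda>0$, stop $g$ at $\tau=n\wedge\inf\{k:R_k>\lambda\}$. Then $\|g_\tau\|\le R_n\wedge\lambda$, and the stopped martingale equals $g$ on $\{R_n\le\lambda\}$. Hence
$$
\mathbb P(\Phi(g)>A\lambda)\le\mathbb P(R_n>\lambda)+\lambda^{-2}\mathbb E(R_n\wedge\lambda)^2.
$$
Integration in $\lambda$ gives $\mathbb E\Phi(g)\le3A\,\mathbb ER_n$. ∎

Together with Proposition 3.1 and (6.2), this proves the bounds for $G_N$ and $\mathfrak h_r$ for finite martingales and all $1\le p<\infty$.

### Continuous time

Let $F_1\subset F_2\subset\cdots$ be finite sets whose union is $\mathbb Q\cap[0,\infty)$.

**Lemma 6.2.** *If $x:[0,\infty)\to X$ is right-continuous, then $\mathfrak h_r(x)=\sup_m\mathfrak h_r(x|_{F_m})$.*

*Proof.* The inequality $\ge$ is clear. Suppose the supremum $A$ is finite. Choose Hilbert subspaces $H_m$ with $\|x|_{F_m}\|_{V^r(H_m)}\le A+1/m$.

For rational $s,t\ge0$, the inner products $\langle x_s,x_t\rangle_{H_m}$ are defined for large $m$ and are bounded. Along a diagonal subsequence they all converge. Therefore $|y|_\infty=\lim_m|y|_{H_m}$ exists on the linear span of the values of $x$ at rational times. It is an inner-product norm dominating $\|\cdot\|$.

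The inclusion of this span into $X$ extends to a contraction $T$ on its Hilbert completion. On the span we have $|\cdot|_T\le|\cdot|_\infty$. So the variation bound $A$ holds for $|\cdot|_T$ along rational times.

Closed balls of $|\cdot|_T$ are images under $T$ of weakly compact balls, and so are closed in $X$. Thus $|\cdot|_T$ is lower semicontinuous on $X$. Approximating any finite set of times from the right by rationals extends the bound to all times. ∎

The corresponding identities for $G_N$ and $\mathcal R$ follow directly from right-continuity. If $\|M^*\|_p<\infty$, then $M$ is a martingale. Apply the finite estimates to $M|_{F_m}$ and use monotone convergence. With (1.1), this proves (1.2) and the first assertion of Theorem C.

For the second assertion of Theorem C, note that $(\sum_i|\langle y_i,x^*\rangle|^2)^{1/2}\le[y_i]_i$ when $\|x^*\|\le1$. In any partition, the $2^j$-th largest increment of $\langle M,x^*\rangle$ is therefore at most $2^{-j/2}G_{2^j}(M)$ in modulus. Hence
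$$
\sup_{\|x^*\|\le1}\operatorname{var}_s\langle M,x^*\rangle\le\sum_{j\ge0}2^{j(1/s-1/2)}G_{2^j}(M).
$$
For $s>2$, the $L^p$-norm of the right side is at most $C\|M^*\|_p$.

Finally, let $M$ be any càdlàg local martingale, and let $(\sigma_m)$ localize $M-M_0$. Put
$$\tau_m=\sigma_m\wedge m\wedge\inf\{t:\|M_t-M_0\|>m\}.$$
Then $\tau_m\to\infty$ almost surely, and $(M^{\tau_m}-M_0)^*\le m+\|M_{\tau_m}-M_0\|$ is integrable. By (1.2), almost surely $\mathfrak h_r(M^{\tau_m})<\infty$ for every $m$.

For such an $\omega$, glue the corresponding Hilbert subspaces by Lemma 5.1. In the resulting space $H_\omega$, the path has finite $r$-variation on bounded intervals. It therefore has one-sided limits in $H_\omega$, and these agree with its limits in $X$. This proves the remaining claims of Theorem B. ∎

## 7. Proof of Theorem D

**Part 1.** Define finite-dimensional lattices by
$$X_0=\mathbb K,\qquad X_{n+1}=\mathbb K\oplus_q(X_n\oplus_tX_n),$$
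and let $X=(\bigoplus_nX_n)_{\ell^2}$. By Minkowski's inequality, $X$ is $t$-convex and $q$-concave with constants one. Its moduli of smoothness and convexity therefore have power types $t$ and $q$ [LT, Section 1.f]. So $X$ is superreflexive, with type $t$ and martingale cotype $q$ [P].

The coordinates of $X_n$ are the nodes of the binary tree of depth $n$, with the first summand $\mathbb K$ at the root. By induction, the norm is the $\ell^q$-norm on vectors supported on a chain, and the $\ell^t$-norm on vectors supported on an antichain.

Let $\omega$ be uniform on $\{-1,1\}^n$, and put
$$f(\omega)=\sum_{k=1}^ne_{(\omega_1,\dots,\omega_k)},\qquad f_j=\mathbb E(f\mid\omega_1,\dots,\omega_j).$$
Then $\|f(\omega)\|=n^{1/q}$.

Fix $\omega$. The nodes $s_k=(\omega_1,\dots,\omega_{k-1},-\omega_k)$, $1\le k\le n$, form an antichain. The $s_k$-coordinate of $f_{k-1}(\omega)$ is $1/2$. For $Y=n^{-1/2}\sum_{j=0}^{n-1}\varepsilon_jf_j(\omega)$, it follows that
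$$\mathbb E_\varepsilon|Y(s_k)|\ge\big|\mathbb E_\varepsilon\,\varepsilon_{k-1}Y(s_k)\big|=\tfrac12n^{-1/2}.$$
Consequently,
$$
\mathcal R\{f_j(\omega)\}_j\ge\mathbb E_\varepsilon\|Y\|\ge\big\|\mathbb E_\varepsilon|Y|\big\|\ge\tfrac12n^{1/t-1/2}.
$$
The ratio to $\|f(\omega)\|$ is at least $\frac12n^{1/t-1/q-1/2}$, which tends to infinity. Since $(f_j)$ is a dyadic martingale, $X$ fails RMF.

**Part 2.** Choose $r>q$ with $1/t-1/r<1/2$. The Pisier–Xu inequality [PX] states that martingale cotype $q<r$ implies
$$\|\operatorname{var}_r(f)\|_r\le C\|f_n\|_r.$$
Type $t$ and Hölder's inequality give $G_N(f)\le CN^{1/t-1/r}\operatorname{var}_r(f)$. The series in Lemma 4.2 is therefore at most $C\operatorname{var}_r(f)$. This gives RMF with exponent $r$, as in the proof of Theorem A. ∎

## 8. Proof of Theorem E

All sequence spaces here are complex and indexed by $\mathbb Z$, and products of sequences are coordinatewise. The operator
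$$(Ua)_k=\frac1\pi\sum_j\frac{a_j}{k-j+1/2}$$
is unitary on $\ell^2$, because its Fourier symbol on $(0,2\pi)$ is $ie^{-i\vartheta/2}$. For $k\ge1$, put
$$c_k=\frac1\pi\sum_{j=1}^k\frac1{k-j+1/2}\ge\frac{\log(k+1)}\pi.$$
Then
$$\|(c_k)_{k=1}^n\|_{4/3}\gtrsim n^{3/4}\log n.\tag{8.1}$$

**Part 1.** Recall that the $R$-bound of a family of operators is the least $C$ such that $\|\sum_i\varepsilon_iT_iy_i\|_{L^2(Z)}\le C\|\sum_i\varepsilon_iy_i\|_{L^2(Y)}$ for all finite choices of $T_i$ in the family and $y_i\in Y$.

Let $\Sigma$ be the countable set of sign sequences with finitely many negative entries. The spaces $Y=\ell^2(\Sigma;\ell^4)$ and $Z=\ell^2(\Sigma;\ell^{4/3})$ are UMD. Define
$$J(a)(y_s)_{s\in\Sigma}=\big(y_s\cdot U(sa)\big)_{s\in\Sigma}.$$
Multiplication by $b$ has norm $\|b\|_2$ from $\ell^4$ to $\ell^{4/3}$. So $J:\ell^2\to\mathcal L(Y,Z)$ is an isometry.

Consider the dyadic martingale $f_k(\omega)=\sum_{j=1}^k\omega_je_j$, for which $\|f_n\|=n^{1/2}$. Fix $\omega$ and extend it by ones to $s\in\Sigma$. Let $y^k$ be $e_k$ placed in component $s$. Then $J(f_k(\omega))y^k=c_ky^k$, while $\|\sum_{k=1}^n\varepsilon_ky^k\|_Y=n^{1/4}$.

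By (8.1), the $R$-bound of $\{J(f_k(\omega))\}_{k\le n}$ is at least a constant times $n^{1/2}\log n$, for every $\omega$. This proves Part 1.

**Part 2.** Put $\Pi(a,b,y)=y\cdot U(ab)$. By Hölder's inequality, this is a trilinear contraction $(\ell^4)^3\to\ell^{4/3}$. Fix a nonzero Schwartz function $\phi$. For $R>1$, set
$$
f(x)=h(x)=\phi(x)\sum_{j=1}^ne^{2\pi iR^jx}e_j,\qquad
g(x)=\phi(x)\sum_{j=1}^ne^{-2\pi iR^jx}e_j.
$$
The product of the three input norms is $Cn^{3/4}$, independently of $R$.

Write $m(\xi)=\xi_3/|\xi|$. For $1\le k\le n$, the $k$-th coordinate of $T(f,g,h)(x)$ equals $e^{2\pi iR^kx}$ times
$$
\sum_{j=1}^n\frac1{\pi(k-j+1/2)}\int_{\mathbb R^3}m(\xi_1+R^j,\xi_2-R^j,\xi_3+R^k)\prod_{l=1}^3\hat\phi(\xi_l)e^{2\pi ix\xi_l}\,d\xi.
$$
As $R\to\infty$, the multiplier tends to $1$, $1/\sqrt3$ or $0$ according as $j<k$, $j=k$ or $j>k$. By dominated convergence, the modulus of this coordinate tends to a limit of at least $c_k|\phi(x)|^3/\sqrt3$. Fatou's lemma and (8.1) give
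$$\liminf_{R\to\infty}\|T(f,g,h)\|_{L^p(\mathbb R;\ell^{4/3})}\gtrsim n^{3/4}\log n.$$
Letting $n\to\infty$ proves unboundedness. ∎
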